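\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\q}{\mathbf{q}}

\begin{document}

\title{Periodic optimal orbits in analytic families and in the discounted problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be an orientation preserving real analytic expanding map of $S^1$, for instance $T(x)=d\,x$ (mod 1). For a potential $A$ and $0<\lambda\le 1$ we study the equation $u(x)+c=\max_{T(y)=x}\{A(y)+\lambda u(y)\}$. Its solutions are the calibrated subactions when $\lambda=1$ and, up to a constant, the discounted subaction $b_\lambda$ when $\lambda<1$.

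We prove the conjecture of Hunt and Ott for every analytic family of potentials which, together with constants and coboundaries, spans a dense subspace of $C^2$. If there are $N$ parameters then, outside a closed set of packing dimension at most $N-1$, the maximizing probability is unique and periodic and the calibrated subaction is piecewise analytic. For one parameter the exceptional set has dimension zero. This applies to the translates of any analytic function with no vanishing Fourier coefficient.

When the parameter is the discount, the result holds for every non-constant analytic $A$: for all $\lambda\in(0,1)$ outside a closed set of dimension zero, the optimal backward orbits converge to finitely many periodic orbits and $b_\lambda$ is piecewise analytic. We also prove the conjecture of Bam\'on, Kiwi, Rivera-Letelier and Urz\'ua: for each $\lambda<1$ and an open and dense set of $C^r$ potentials, $1\le r\le\infty$, the graph of $b_\lambda$ consists of finitely many arcs of unstable manifolds of periodic orbits.
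\end{abstract}

\section{Introduction}

Let $T$ be a real analytic map of $S^1=\R/\mathbb{Z}$, of degree $d\ge2$, with $T'>1$ and $T(0)=0$. The basic example is $T(x)=d\,x$ (mod 1). Given a potential $A:S^1\to\R$ of class $C^1$, we write $m(A)$ for the supremum of $\int A\,d\mu$ over the $T$-invariant probabilities. Those which attain it are called {\bf maximizing}. See \cite{CLT} and \cite{Jen} for background.

For $0<\lambda\le1$ we are interested in the continuous functions $u$ which satisfy, for some constant $c$,
\begin{equation}\label{bell}
u(x)+c=\max_{T(y)=x}\{A(y)+\lambda\,u(y)\},\qquad x\in S^1.
\end{equation}
When $\lambda<1$ they differ by constants from the {\bf $\lambda$-calibrated subaction} $b_\lambda$, the only solution with $c=0$. When $\lambda=1$ we must have $c=m(A)$, and the solutions are the {\bf calibrated subactions}. They exist, but they need not be unique up to a constant. For $T(x)=d\,x$, Iturriaga, Lopes and Mengue \cite{ILM} proved that $b_\lambda-\frac{m(A)}{1-\lambda}$ converges, as $\lambda\to1$, to a particular calibrated subaction $V$. They also showed, by an example on the shift, that the zero temperature limit can select a different one.

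This leaves two questions: what do $b_\lambda$ and $V$ look like, and where do the optimal orbits go? The expected answer is that, with rare exceptions, everything is governed by finitely many periodic orbits. For a solution $u$ of (\ref{bell}) put
$$R=u\circ T+c-A-\lambda u\ \ge0,\qquad \Lambda=\{x:\ R(T^n(x))=0\ \text{for all}\ n\ge0\}.$$
The backward orbits which realize the maximum in (\ref{bell}) accumulate on $\Lambda$. For $\lambda=1$ the maximizing probabilities are the invariant probabilities carried by $\Lambda$, because $\int R\,d\mu=m(A)-\int A\,d\mu$ for invariant $\mu$. We say that the pair $(\lambda,A)$ is {\bf locked} if $\lambda<1$ and $\Lambda$ is finite, or if $\lambda=1$ and $\Lambda$ is a single periodic orbit. This does not depend on the choice of $u$ (see Lemma \ref{lock}).

\medskip

For $\lambda=1$, Hunt and Ott \cite{HO} conjectured that in a typical parametrized family of smooth potentials almost every member has a periodic maximizing probability. Bousch \cite{Bou} proved this for $T(x)=2x$ and the family $\cos2\pi(x-t)$, where the exceptional set has Hausdorff dimension zero. His proof, like those for the other explicit families that we know of (see for instance \cite{FSS}), depends on showing that the maximizing probabilities are Sturmian.

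The general results are about generic or prevalent potentials. Periodic optimization is generic in the Lipschitz topology \cite{Con}, and in the H\"older and $C^1$ topologies \cite{HLMXZ}. It is prevalent among Lipschitz potentials on subshifts of finite type \cite{HKL}. The work closest to ours is that of Gao, Shen and Zhang \cite{GSZ}. For analytic expanding circle maps they prove prevalence in spaces of analytic potentials, by a perturbation with infinitely many parameters. They deduce that in a residual set of $C^r$ families almost every parameter is locked. These theorems do not decide the question for a given family, and they do not bound the dimension of the exceptional set.

An {\bf analytic family} is a real analytic function $(t,x)\mapsto A_t(x)$ on $U\times S^1$, where $U\subset\R^N$ is open and connected. We call it {\bf non-degenerate} (for $\lambda$) if the functions $A_t$, the constants and the {\bf coboundaries} $\psi\circ T-\lambda\psi$, $\psi\in C^2$, span a dense subspace of $C^2(S^1)$. For instance, suppose that $A$ is analytic and $\hat A(n)\neq0$ for all $n\ne0$. Then $A_t(x)=A(x-t)$ is non-degenerate for all $T$ and $\lambda$, since a functional which vanishes on these translates and on the constants vanishes on every $e^{2\pi inx}$.

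Our first result is the following.

\begin{theorem}\label{fam}
Fix $0<\lambda\le1$ and let $A_t$, $t\in U\subset\R^N$, be a non-degenerate analytic family. The set of $t$ for which $(\lambda,A_t)$ is not locked is closed in $U$ and has packing dimension at most $N-1$.

For every other $t$ the solution of (\ref{bell}) is unique up to a constant and piecewise analytic. If $\lambda=1$, then for these $t$ the maximizing probability is unique, periodic and locally constant in $t$.
\end{theorem}

Piecewise always means with finitely many pieces. Packing dimension bounds Hausdorff dimension from above, so for $N=1$ we get an exceptional set of dimension zero, as in Bousch's theorem.

For $\lambda=1$ the theorem also settles the selection problem at the locked parameters. Let $\phi_\beta$ be the main eigenfunction of the Ruelle operator of $\beta A_t$, with $\phi_\beta(0)=1$. The family $\frac1\beta\log\phi_\beta$ is equicontinuous and its limit points, as $\beta\to\infty$, are calibrated subactions (see \cite{CLT}). So at these parameters it converges, and the zero temperature limit agrees with $V$ up to a constant.

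\medskip

{\bf Remark 1:} The bound $N-1$ is optimal: for $\lambda=1$ the exceptional set disconnects $U$ as soon as two different locked orbits occur in the family. Some hypothesis on the family is necessary (see Example \ref{ex}). A family of trigonometric polynomials of bounded degree is degenerate, and we do not prove the Hunt--Ott conjecture for such families.

\medskip

We now turn to $\lambda<1$. The graph of $b_\lambda$ is the upper boundary of the attractor of the skew product
$$\Phi(x,v)=(T(x),\,\lambda v+A(x)),\qquad (x,v)\in S^1\times\R$$
(see \cite{BKRU}, \cite{LO}). We say that this graph is {\bf of finite type} if it contains finitely many periodic orbits of $\Phi$ and is a finite union of arcs of their unstable manifolds. If the discount is taken as the parameter, then every analytic potential behaves in the expected way. This includes all trigonometric polynomials.

\begin{theorem}\label{disc}
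Let $A$ be real analytic and not constant. The set of $\lambda\in(0,1)$ for which $(\lambda,A)$ is not locked is closed in $(0,1)$ and has packing dimension zero. For every other $\lambda$ the function $b_\lambda$ is piecewise analytic and its graph is of finite type.
\end{theorem}

Bam\'on, Kiwi, Rivera-Letelier and Urz\'ua conjectured, for $T(x)=d\,x$ and each fixed $\lambda$, that the boundaries of the attractor are of finite type for a $C^1$ generic potential (see Section 1.4 in \cite{BKRU} and the introduction of \cite{LO}). Lopes and Oliveira \cite{LO} obtained the conclusion under a twist condition and a combinatorial condition. We prove the conjecture in all the $C^r$ topologies.

\begin{theorem}\label{bkru}
Fix $0<\lambda<1$ and $r\in\{1,2,\dots,\infty\}$. For $A$ in an open and dense subset of $C^r(S^1)$, the pair $(\lambda,A)$ is locked and the graph of $b_\lambda$ is of finite type.
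\end{theorem}

The lower boundary is treated by replacing $A$ with $-A$.

The main step is Proposition \ref{hyp}: the analytic potentials which are not locked lie in a family of hyperplanes, and this family has dimension zero. We use several earlier ideas. The transversality theorem quoted in Lemma \ref{ent} is due to Gao and Shen \cite{GS}, and that lemma adapts their zero entropy argument to the discounted problem. The distinction between tangential and transversal branching comes from \cite{GSZ}. So does the idea that transversal branching forces a linear identity on $A$, which goes back to the pre-Sturmian condition of \cite{Bou} (see also \cite{HJ}). A countable covering by subshifts of small entropy, as in Lemma \ref{thin}, is also used in \cite{HKL}. The new point is that all the identities can be placed in a single zero-dimensional set which does not depend on the potential, so that no perturbation of the family is needed.

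Sections 2 and 3 contain the preparatory lemmas. Theorem \ref{fam} is proved in Section 4, and Theorems \ref{disc} and \ref{bkru} in Section 5.

\section{Optimal paths and locked pairs}

In this section $A$ is $C^1$, $0<\lambda\le1$, and $u$ is a solution of (\ref{bell}). We put $\theta=1/\min T'<1$. We write $|x-y|$ for the distance on $S^1$ and $|J|$ for the Lebesgue measure of a set $J$.

A {\bf path} from $x$ is a sequence $\y=(y_k)_{k\ge0}$ with $y_0=x$ and $T(y_{k+1})=y_k$. The paths form a compact space for the metric $\rho(\y,\z)=\sup_k2^{-k}|y_k-z_k|$. Two paths from the same point {\bf split} if $y_1\ne z_1$. This is a closed condition, since different preimages of a point are uniformly separated.

For $s\in\R$, let $\y(s)$ be the path from $y_0+s$ which depends continuously on $s$ and satisfies $\y(0)=\y$. Then $|y_k(s)-y_k|\le\theta^k|s|$, and we can define
$$H_\y(s)=\sum_{k\ge1}\lambda^{k-1}\,[A(y_k(s))-A(y_k)].$$
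The derivative $H'_\y(s)$ is continuous in $(\y,s)$. We call
$$H'_\y(0)=\sum_{k\ge1}\lambda^{k-1}\frac{A'(y_k)}{(T^k)'(y_k)}$$
the {\bf slope} of $\y$. If $A$ is analytic then so is $H_\y$, because the inverse of the lift of $T$ extends to a holomorphic contraction of a narrow strip around $\R$.

A path is {\bf optimal} if $R(y_k)=0$ for all $k\ge1$. There is an optimal path from every point. Its $n$-th term lies in the compact set $\Lambda_n=\{y:R(T^j(y))=0,\ 0\le j<n\}$, and these sets decrease to $\Lambda$. The optimal paths from a point of $\Lambda$ are exactly the paths from that point which are contained in $\Lambda$. In particular $T(\Lambda)=\Lambda\neq\emptyset$.

A point is a {\bf tie} if $R$ vanishes at two of its preimages. The set $\Gamma$ of ties is closed. Over an arc without ties the preimage at which $R=0$ is unique and has closed graph, so it follows a single inverse branch of $T$.

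For $\lambda<1$ and a function $\varphi$ we also write $S_\varphi(\y)=\sum_{k\ge1}\lambda^{k-1}\varphi(y_k)$. Then $b_\lambda(x)$ is the maximum of $S_A$ over the paths from $x$, and it is attained exactly at the optimal ones.

\begin{lemma}\label{ineq}
If $\y$ is optimal then $u(y_0+s)-u(y_0)\ge H_\y(s)$ for all $s$, with equality if and only if $\y(s)$ is optimal. In particular $u$ is Lipschitz, with constant $\frac{\theta}{1-\theta}\|A'\|_\infty$.
\end{lemma}

\begin{proof}
For any path,
$$u(y_0)=\sum_{k=1}^n\lambda^{k-1}[A(y_k)-c+R(y_k)]+\lambda^nu(y_n).$$
Subtract this from the same identity for $\y(s)$ and let $n\to\infty$. As $u$ is uniformly continuous and $\y$ is optimal, we obtain
$$u(y_0+s)-u(y_0)=H_\y(s)+\sum_{k\ge1}\lambda^{k-1}R(y_k(s)).\qedhere$$
\end{proof}

\begin{lemma}\label{acc}
If $x$ is an accumulation point of $\Gamma$, then there are two optimal paths from $x$ which split and have the same slope.
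\end{lemma}

\begin{proof}
Take ties $x+s_n$ with $0\ne s_n\to0$, and optimal paths $\y^n,\z^n$ from $x+s_n$ which split. Along a subsequence they converge to optimal paths $\y,\z$ from $x$ which split. By Lemma \ref{ineq},
$$H_\y(s_n)\le u(x+s_n)-u(x)\le-H_{\y^n}(-s_n).$$
Both bounds are $s_nH'_\y(0)+o(s_n)$. So $(u(x+s_n)-u(x))/s_n$ tends to the slope of $\y$. For the same reason it tends to the slope of $\z$.
\end{proof}

\begin{lemma}\label{lock}
1. $\Lambda$ is finite if and only if $\Lambda\cap\Gamma=\emptyset$.\newline
2. If $\lambda=1$ and $\Lambda$ is a single periodic orbit, then every solution of (\ref{bell}) differs from $u$ by a constant.\newline
3. If $(\lambda,A)$ is locked, then all nearby pairs in $(0,1]\times C^1(S^1)$ are locked, and their sets $\Lambda$ are contained in that of $(\lambda,A)$.
\end{lemma}

\begin{proof}
Proof of 1.: The condition $\Lambda\cap\Gamma=\emptyset$ says that $T:\Lambda\to\Lambda$ is a bijection. This is true if $\Lambda$ is finite. Conversely, if it is a bijection then its inverse is uniformly continuous, and hence contracts by $\theta$ all distances smaller than some $\delta$. Cover $\Lambda$ by $M$ subsets of diameter less than $\delta$. Applying the inverse $n$ times, we cover $\Lambda$ by $M$ sets of diameter less than $\theta^n\delta$. So $\Lambda$ has at most $M$ points.

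\medskip

Proof of 2.: Let $\tilde u$ be another solution, with corresponding function $\tilde R$, and let $w=\tilde u-u$. Then $w\circ T-w=\tilde R-R$. The probability on the orbit $\Lambda$ is maximizing, so $\tilde R=0$ on $\Lambda$, and $w$ is equal to a constant $w_0$ there.

Along a path which is optimal for $u$, the sequence $w(y_k)$ is non-increasing and the path accumulates on $\Lambda$. Hence $w\ge w_0$. Along a path which is optimal for $\tilde u$ we have $w(y_k)-w(y_{k-1})=R(y_k)\ge0$. As $w$ is bounded, $R(y_k)\to0$, so this path also accumulates on $\Lambda$. Hence $w\le w_0$.

\medskip

Proof of 3.: Let $(\lambda_n,A_n)\to(\lambda,A)$ and take solutions $u_n$ with $u_n(0)=0$. By Lemma \ref{ineq} they are uniformly Lipschitz. Every limit point solves (\ref{bell}) for $(\lambda,A)$, and this solution is unique up to a constant. Therefore the corresponding functions $R_n$ converge uniformly to $R$. It follows that for large $n$ the set $\Lambda$ of $(\lambda_n,A_n)$ lies in any given neighborhood of the set $\Lambda$ of $(\lambda,A)$. Since $T$ is expanding, a forward orbit which stays close enough to a finite union of periodic orbits is contained in it.
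\end{proof}

\begin{lemma}\label{pieces}
Suppose that $(\lambda,A)$ is locked. Then every optimal path is of the form $\p(s)$, where $\p$ is a periodic path in $\Lambda$ and $s\in\R$.

Suppose in addition that $A$ is analytic, or that different optimal paths from the same point always have different slopes. Then $u$ is piecewise of the form $u(y_0+s)=u(y_0)+H_\y(s)$ with $\y$ optimal. If $\lambda<1$, the graph of $b_\lambda$ is of finite type.
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that the closed $\delta$-neighborhood $W$ of $\Lambda$ contains no tie. If $\p$ is a periodic path in $\Lambda$ and $|s|\le\delta$, then $\p(s)$ is the only optimal path from $p_0+s$. Choose $n$ such that $\Lambda_n$ lies in the interior of $W$. For an optimal path $\y$, the tail $(y_{n+k})_{k\ge0}$ is then one of these paths $\p(s)$. Applying $T^n$ to each term we get the first claim.

It also follows that there are only finitely many optimal paths $\y^1,\dots,\y^M$ from a given point $x$. Let $s$ be small and let $\z$ be optimal from $x+s$. By the continuity of $R$, the terms $z_0,\dots,z_n$ are those of some $\y^i(s)$. Since $y^i_n$ is interior to $W$, the remaining terms agree too. By Lemma \ref{ineq},
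$$u(x+s)=u(x)+\max_iH_{\y^i}(s)\qquad\text{for small }s.$$
Under either of the additional hypotheses, a single function $H_{\y^i}$ attains this maximum for all small $s>0$, and the same is true for small $s<0$. The second claim follows by compactness.

Let $\lambda<1$. A periodic orbit of $\Phi$ is contained in the graph of $b_\lambda$ exactly when it lies over a periodic orbit in $\Lambda$. The unstable manifold of the periodic point $(p_0,S_A(\p))$ is the curve $s\mapsto(p_0+s,S_A(\p(s)))$. By the first claim, each piece of the graph is an arc of such a curve.
\end{proof}

\section{Sets of dimension zero}

The {\bf packing dimension} of a metric space $X$ is the infimum, over the countable covers $X=\bigcup X_i$, of the supremum of the upper box dimensions of the $X_i$ (see \cite{Fal}). We call $X$ {\bf thin} if its packing dimension is zero. The following facts come directly from counting covers. Thin spaces are separable. Subsets, countable unions, finite products and locally H\"older images of thin spaces are thin. If $X$ is thin, a Lipschitz image of a subset of $X\times\R^{N-1}$ has packing dimension at most $N-1$.

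Let $\tau_0,\dots,\tau_{d-1}:[0,1]\to[0,1]$ be the inverse branches of $T$, in increasing order. For $a\in\{0,\dots,d-1\}^{\mathbb N}$ put $\chi(a)=\lim_n\tau_{a_0}\circ\dots\circ\tau_{a_n}(0)$. As a map to $S^1$, $\chi$ is onto and at most two to one, and it semiconjugates the shift to $T$. If two sequences share their first $n$ symbols, their images are within distance $\theta^n$.

Let $\mathcal Z$ be the set of all paths which are contained in $\chi(\Sigma)$ for some subshift $\Sigma$ of zero topological entropy. It does not depend on any potential. It contains the two paths
$$\mathbf 0=(0,0,0,\dots),\qquad \mathbf 0^*=(0,\tau_1(0),\tau_0\tau_1(0),\tau_0^2\tau_1(0),\dots),$$
which split.

\begin{lemma}\label{thin}
$\mathcal Z$ is thin.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. For $n\ge1$ and a set $\mathcal W$ of at most $e^{\varepsilon n}$ words of length $n$, let $\Sigma_{\mathcal W}$ be the set of sequences all of whose subwords of length $n$ belong to $\mathcal W$. There are countably many such sets, and each subshift of zero entropy is contained in one of them.

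At most $e^{\varepsilon(2j+n)}$ words of length $2j$ occur in $\Sigma_{\mathcal W}$. Put $\eta=\max\{\theta,1/2\}$. If the $j$-th terms of two paths have codes which share their first $2j$ symbols, then the distance between the paths is at most $\eta^j$. So the set of paths contained in $\chi(\Sigma_{\mathcal W})$ has upper box dimension at most $2\varepsilon/|\log\eta|$. As $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{ent}
Let $A$ be analytic and $0<\lambda\le1$. Then either $R\equiv0$, or every path contained in $\Lambda$ belongs to $\mathcal Z$.
\end{lemma}

\begin{proof}
We use the following theorem of Gao and Shen (Theorem 2.1 in \cite{GS}, (i)$\Rightarrow$(v), in our notation): {\it if $H_\y\equiv H_\z$ on $\R$ for two different paths from the same point, then $A-(\psi\circ T-\lambda\psi)$ is constant for some continuous $\psi$.}

In that case $w=u-\psi$ satisfies, for every $n$,
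$$w(x)=\lambda^n\max_{T^n(y)=x}w(y)+\text{constant}.$$
The oscillation of the right side tends to zero, so $w$ is constant. Then $R$ is constant, and so $R\equiv0$. We may therefore assume that $H_\y\not\equiv H_\z$ for all different paths from the same point.

For $x\in[0,1]$ and a sequence $a^-=(a_{-1},a_{-2},\dots)$, consider the path from $x$ with terms $\tau_{a_{-k}}\circ\dots\circ\tau_{a_{-1}}(x)$. Let $X(a^-)$ be the set of $x\in[0,1]$ for which this path is optimal. We claim that a given $x$ is an accumulation point of $X(a^-)$ for at most two sequences $a^-$.

Otherwise two of the sequences have $x$ as an accumulation point from the same side. Let $\y\ne\z$ be the corresponding paths from $x$, which are optimal. By Lemma \ref{ineq}, on that side of $0$ there are arbitrarily small $s$ with $H_\y(s)\ge H_\z(s)$, and arbitrarily small $s$ with $H_\y(s)\le H_\z(s)$. So the zeros of the analytic function $H_\y-H_\z$ accumulate at $0$, which contradicts our assumption. This proves the claim.

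Suppose now that the subshift $\chi^{-1}(\Lambda)$ has positive topological entropy. Then it carries an ergodic probability of entropy $h>0$, which we view as a stationary process $(a_n)_{n\in\mathbb Z}$ with past $a^-$ and future $a^+=(a_n)_{n\ge0}$. By the ergodic theorem applied to the information function,
$$-\frac1n\log\mathbb P(a_0,\dots,a_{n-1}\,|\,a^-)\to h\qquad\text{almost surely}.$$
So the conditional law of $a^+$ given $a^-$ has no atoms. The reversed process has the same entropy, so the conditional law of $a^-$ given $a^+$ has no atoms either.

Almost surely $\chi(a^+)\in X(a^-)$. The set $X(a^-)$ has at most countably many isolated points, so almost surely $\chi(a^+)$ is an accumulation point of it. By the claim, the conditional law of $a^-$ given $a^+$ is then carried by at most two points. This is a contradiction.
\end{proof}

\begin{lemma}\label{zeros}
Let $X$ be thin and let $U\subset\R^N$ be open and connected. Let $f:X\times U\to\R$ be such that each $f(\xi,\cdot)$ is analytic and not identically zero. Suppose that $f$ and all its derivatives $\partial_t^\alpha f$ are locally H\"older on $X\times U$. Then
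$$\{t\in U:\ f(\xi,t)=0\ \text{for some}\ \xi\in X\}$$
has packing dimension at most $N-1$.
\end{lemma}

\begin{proof}
Suppose that $f(\xi,t)=0$. Taking a non-zero derivative of least order, we find $g=\partial^\alpha_tf$ and an index $i$ such that $g(\xi,t)=0$ and $\partial_{t_i}g(\xi,t)\ne0$. There are countably many pairs $(\alpha,i)$, and $X\times U$ is separable. So it is enough to consider the zeros of one such $g$ in a set $X'\times Q$, where $Q$ is a cube, $|\partial_{t_i}g|$ is bounded away from zero, $\nabla_tg$ is bounded, and $g$ is H\"older with some exponent $\gamma\le1$.

Let $t^*\in\R^{N-1}$ be $t$ with its $i$-th coordinate removed. For two zeros $(\xi,t)$ and $(\tilde\xi,\tilde t)$ of $g$ in $X'\times Q$, the mean value theorem gives
$$|t_i-\tilde t_i|\le M\,\big(\mathrm{dist}(\xi,\tilde\xi)^\gamma+|t^*-\tilde t^*|\big)$$
with a fixed constant $M$. Thus, on the set of these zeros, $t$ is a Lipschitz function of $(\xi,t^*)$ when $X$ is given the metric $\mathrm{dist}^\gamma$. The space $X$ is still thin in this metric.
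\end{proof}

\section{Periodic optimization in analytic families}

Let $\mathcal I_\lambda$ be the space of continuous linear functionals on $C^2(S^1)$ which vanish on the constants and on the coboundaries $\psi\circ T-\lambda\psi$. We give it the dual norm. The aim of this section is the next result.

\begin{proposition}\label{hyp}
For each $0<\lambda\le1$ there is a thin set $\mathcal N\subset\mathcal I_\lambda\setminus\{0\}$ with the following property: if $A$ is analytic and $(\lambda,A)$ is not locked, then $\nu(A)=0$ for some $\nu\in\mathcal N$.
\end{proposition}

We will need two kinds of functionals. The first compares the values (if $\lambda<1$) or the slopes (if $\lambda=1$) of two paths $\y,\z$ from the same point:
$$\nu_{\y,\z}(\varphi)=
\begin{cases}
S_\varphi(\y)-S_\varphi(\z),&\lambda<1,\\[2mm]
\displaystyle\sum_{k\ge1}\Big[\frac{\varphi'(y_k)}{(T^k)'(y_k)}-\frac{\varphi'(z_k)}{(T^k)'(z_k)}\Big],&\lambda=1.
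\end{cases}$$

\begin{lemma}\label{pair}
The functional $\nu_{\y,\z}$ belongs to $\mathcal I_\lambda$ and is a H\"older function of $(\y,\z)$. It is not zero if $\y\ne\z$.
\end{lemma}

\begin{proof}
For $\varphi=\psi\circ T-\lambda\psi$ the series telescope. The value of a path is $\psi(y_0)$ when $\lambda<1$, and its slope is $\psi'(y_0)$ when $\lambda=1$. So $\nu_{\y,\z}\in\mathcal I_\lambda$.

If the paths move by at most $4^{-n}$, their first $n$ terms move by at most $2^{-n}$. The functional then changes by $O(2^{-n}+\lambda^n)$ in the first case and by $O(2^{-n}+\theta^n)$ in the second. This gives the H\"older property.

Let $k$ be the first index with $y_k\ne z_k$. These two points have the same image, so they are not both periodic. Say $y_k$ is not periodic. Then it occurs at most once in each path. For $\lambda<1$, the functional is a measure which gives $y_k$ the mass $\lambda^{k-1}$, or the mass $\lambda^{k-1}-\lambda^{j-1}$ for some $j\ne k$. This is not zero. For $\lambda=1$, the functional is the integral of $\varphi'$ against a finite signed measure. The mass of $y_k$ is $1/(T^k)'(y_k)$, or this number minus $1/(T^j)'(y_k)$ for some $j\ne k$. It is not zero because $T'>1$. A measure which annihilates all derivatives is a multiple of Lebesgue measure, so it cannot have an atom.
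\end{proof}

The second kind is needed only for $\lambda=1$. Consider the thin subsets of the circle
$$E_0=\{y_0+s:\ \y\in\mathcal Z,\ s\in\mathbb Q\},\qquad E=E_0\cup T^{-1}(E_0).$$
From now on a closed arc is a proper one, and it may be a single point. A set $F$ is {\bf admissible} if it is a finite union of disjoint closed arcs with endpoints in $E$, and $T$ is injective on $F$ outside a finite set. For such an $F$ and a Borel set $J$, put
$$F_k(J)=F\cap T^{-1}(F)\cap\dots\cap T^{-(k-1)}(F)\cap T^{-k}(J),\qquad k\ge1.$$
Then $F_{k+1}(J)=F_1(F_k(J))$ and $|F_k(J)|\le\theta^k$. So we can define
$$L_{F,J}(\varphi)=\sum_{k\ge1}\int_{F_k(J)}\varphi'(y)\,dy.$$
Let $\mathcal G$ be the set of finite integer combinations of the evaluations $\varphi\mapsto\varphi(y)$, $y\in E$, and of the functionals $L_{F,J}$, where $F$ is admissible and $J$ is a closed arc with endpoints in $E$.

\begin{lemma}\label{G}
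$\mathcal G$ is a thin subset of the dual of $C^2(S^1)$.
\end{lemma}

\begin{proof}
The evaluation at $y$ is a Lipschitz function of $y$. Fix the number of arcs of $F$, and describe each arc of $F$, and also $J$, by the endpoints of a lift to $\R$. If these endpoints move by at most $\varepsilon$, the new sets satisfy $|F\triangle\tilde F|+|J\triangle\tilde J|\le M\varepsilon$, where $M$ depends only on the number of arcs. Taking a preimage multiplies measure by at most $d$. Therefore
$$\|L_{F,J}-L_{\tilde F,\tilde J}\|\le\sum_{k\ge1}|F_k(J)\triangle\tilde F_k(\tilde J)|\le\sum_{k\ge1}\min\{2\theta^k,\,2Md^k\varepsilon\}=O(\varepsilon^\gamma),$$
for any $\gamma\in(0,1)$ such that $\theta^{1-\gamma}d^\gamma<1$. So $\mathcal G$ is a countable union of H\"older images of thin sets.
\end{proof}

\begin{lemma}\label{graph}
Let $\lambda=1$ and let $A$ be analytic, with $R\not\equiv0$. Suppose that $\Lambda$ contains a tie but no accumulation point of $\Gamma$. Then $\nu(A)=0$ for some non-zero $\nu\in\mathcal G\cap\mathcal I_1$.
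\end{lemma}

\begin{proof}
The set $\Gamma\cap\Lambda$ is finite, and $\Gamma\setminus\Lambda$ is closed. Also $\Lambda\ne S^1$. So we can choose a rational $\delta>0$ such that the closed $\delta$-neighborhood $W$ of $\Lambda$ is not the whole circle and $\Gamma\cap W\subset\Lambda$. The set $W$ is a union of disjoint closed arcs $W_1,\dots,W_q$. By Lemma \ref{ent} we have $\Lambda\subset E_0$, and the endpoints of the $W_j$ are also in $E_0$. Put
$$F=\{y:\ R(y)=0,\ T(y)\in W\}.$$

Over each of the finitely many components of $W\setminus\Gamma$, the closed set $F$ follows one inverse branch. The map $T:F\to W$ is onto, and it is one to one except over the finite set $\Gamma\cap W$.

We claim that $F\subset W$. Let $y\in F$. If $T(y)\in\Lambda$ then $y\in\Lambda$. Otherwise let $x$ be a point of $\Lambda$ nearest to $T(y)$. The short arc from $T(y)$ to $x$ contains no tie, except possibly $x$. So the inverse branch through $y$ takes $x$ to a point where $R=0$. This point belongs to $\Lambda$ and is within $\theta\delta$ of $y$, which proves the claim.

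It follows that $F$ is a union of disjoint closed arcs $I_1,\dots,I_n$. Their endpoints are mapped by $T$ into $\partial W\cup(\Gamma\cap W)\subset E_0$. In particular $F$ is admissible.

\medskip

For each $l$ define $i(l)$ and $j(l)$ by $I_l\subset W_{i(l)}$ and $T(I_l)\subset W_{j(l)}$. As $T^{-1}(W_j)$ consists of $d$ disjoint arcs, each mapped injectively, $T$ is injective on each $I_l$. Every index $j\in\{1,\dots,q\}$ occurs as some $j(l)$, and the index of an arc $W_j$ which contains a tie occurs at least twice. Hence $n\ge q+1$.

Let $e_1,\dots,e_q$ be the canonical basis of $\R^q$. The linear system
\begin{equation}\label{cycle}
\sum_{l=1}^nc_l=0,\qquad\sum_{l=1}^nc_l\,(e_{j(l)}-e_{i(l)})=0
\end{equation}
has rank at most $1+(q-1)<n$. So it has a non-zero integer solution $(c_l)$.

Let $w_j$ be the left endpoint of $W_j$ and $x_l$ the left endpoint of $I_l$. Let $J_l\subset W$ be the arc from $w_{i(l)}$ to $x_l$, and $J_l'\subset W$ the arc from $w_{j(l)}$ to $T(x_l)$. We define $\nu\in\mathcal G$ by
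$$\nu(\varphi)=\sum_{l=1}^nc_l\,\big[\varphi(x_l)+L_{F,J_l}(\varphi)-L_{F,J'_l}(\varphi)\big].$$
Take a smooth $\varphi$ which is equal to $c_l$ near $I_l$, for each $l$. Then $\varphi'=0$ on $F$, so $\nu(\varphi)=\sum c_l^2>0$. Thus $\nu\ne0$.

\medskip

Now suppose that $\varphi\in C^2$ satisfies $\varphi=\psi\circ T-\psi+\kappa$ on $F$, where $\psi$ is Lipschitz and $\kappa$ is a constant. For a Borel set $J\subset W$, a change of variables gives
$$\int_J\psi'=\int_{F_1(J)}(\psi\circ T)'=\int_{F_1(J)}\varphi'+\int_{F_1(J)}\psi'.$$
Since $F_1(J)\subset F\subset W$, we can iterate this identity, and the remainder $\int_{F_k(J)}\psi'$ tends to zero. So $L_{F,J}(\varphi)=\int_J\psi'$. The $l$-th bracket in the definition of $\nu$ is therefore
$$\varphi(x_l)+\big(\psi(x_l)-\psi(w_{i(l)})\big)-\big(\psi(T(x_l))-\psi(w_{j(l)})\big)=\kappa+\psi(w_{j(l)})-\psi(w_{i(l)}).$$
By (\ref{cycle}) we get $\nu(\varphi)=0$.

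This applies to the constants and to the coboundaries, so $\nu\in\mathcal I_1$. It also applies to $A$, because $A=u\circ T-u+m(A)$ on $F$ and $u$ is Lipschitz.
\end{proof}

\noindent
\textbf{Proof of Proposition \ref{hyp}:} Let $\mathcal N_0$ be the set of the functionals $\nu_{\y,\z}$, where $\y\ne\z$ are paths in $\mathcal Z$ from the same point. By Lemmas \ref{thin} and \ref{pair} it is a thin subset of $\mathcal I_\lambda\setminus\{0\}$.

For $\lambda<1$ we take $\mathcal N=\mathcal N_0$. Suppose that $(\lambda,A)$ is not locked. If $R\equiv0$, the paths $\mathbf 0$ and $\mathbf 0^*$ are optimal. If $R\not\equiv0$, Lemmas \ref{lock} and \ref{ent} give a tie in $\Lambda$, and two optimal paths from it which split and belong to $\mathcal Z$. In both cases the two paths have the same value $S_A$, as required.

For $\lambda=1$, let $\mathcal N$ consist of $\mathcal N_0$, the non-zero elements of $\mathcal G\cap\mathcal I_1$, and the countably many differences of two distinct periodic probabilities. This set is thin by Lemma \ref{G}. Suppose that $(1,A)$ is not locked. If $R\equiv0$, all paths are optimal, so $\mathbf 0$ and $\mathbf 0^*$ have the same slope by Lemma \ref{ineq}. If $R\not\equiv0$, there are three cases.

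1. $\Lambda$ contains an accumulation point of $\Gamma$. Lemma \ref{acc} gives two different paths in $\Lambda$ from that point with the same slope. They belong to $\mathcal Z$ by Lemma \ref{ent}.

2. $\Lambda$ contains a tie but no accumulation point of $\Gamma$. Then Lemma \ref{graph} applies.

3. $\Lambda$ contains no tie. Then $\Lambda$ is finite, so it contains two periodic orbits. The average of $A$ is $m(A)$ on both.

In each case some element of $\mathcal N$ vanishes on $A$.
\qed

\bigskip

\noindent
\textbf{Proof of Theorem \ref{fam}:} Define $f(\nu,t)=\nu(A_t)$ on $\mathcal N\times U$. The map $t\mapsto A_t$ is analytic with values in $C^2(S^1)$. So $f$ is analytic in $t$, and each derivative $\partial_t^\alpha f(\nu,t)=\nu(\partial^\alpha_tA_t)$ is locally Lipschitz in $(\nu,t)$. No function $f(\nu,\cdot)$ vanishes identically, because $\nu$ is a non-zero element of $\mathcal I_\lambda$ and the family is non-degenerate. The bound on the dimension now follows from Proposition \ref{hyp} and Lemma \ref{zeros}. The other assertions follow from Lemmas \ref{lock} and \ref{pieces}.
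\qed

\bigskip

The same argument shows that a single direction of perturbation serves for all analytic potentials. For $\lambda=1$ this sharpens the prevalence theorem of \cite{GSZ} in the space of all analytic functions.

\begin{corollary}\label{probe}
For each $0<\lambda\le1$ there is an analytic function $B$ such that, for every analytic $A$, the pair $(\lambda,A+tB)$ is locked for all $t\in\R$ outside a set of packing dimension zero.
\end{corollary}

\begin{proof}
Let $B_s$, $s\in\R$, be a non-degenerate analytic family. By Lemma \ref{zeros} there is an $s$ such that $\nu(B_s)\ne0$ for all $\nu\in\mathcal N$. Take $B=B_s$ and apply Lemma \ref{zeros} to $\nu(A)+t\,\nu(B)$.
\end{proof}

\section{The discounted problem and the boundary of the attractor}

For a fixed $A$, a tie between two paths $\y$ and $\z$ is a zero of the power series $\sum_k\lambda^{k-1}[A(y_k)-A(z_k)]$. This series can vanish identically, for instance when $T(x)=d\,x$, $A$ is even and $z_k=-y_k$. The next lemma restricts this possibility.

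\begin{lemma}\label{rigid}
Let $A$ be analytic and not constant. Let $\y,\z$ be paths from $x$ which split, and suppose that $A(y_k)=A(z_k)$ for all $k$. Then neither path is periodic, and the forward orbit of $x$ is finite.
\end{lemma}

\begin{proof}
The level sets of $A$ are finite. If $\y$ is periodic, then $z_1$ is not a periodic point, so $z_1,z_2,\dots$ are all different. But $A$ takes only finitely many values on them, which is impossible. The same holds with the paths exchanged.

Consider the subset of the torus
$$Y=\{(y,z):\ A(T^n(y))=A(T^n(z))\ \text{for all}\ n\ge0\}.$$
It contains the diagonal and is mapped into itself by $T\times T$. It contains the points $\zeta_k=(y_k,z_k)$. These are all different, because $\zeta_k$ first reaches the diagonal after exactly $k$ iterations.

The set $\{A(y)=A(z)\}$ is the zero set of a non-zero analytic function on a compact surface. By Puiseux's theorem it is a finite graph, whose closed edges have analytic parametrizations and whose open edges are smooth curves. On a closed edge, each function $A(T^n(y))-A(T^n(z))$ vanishes identically or has finitely many zeros. So $Y$ is the union of some of the closed edges and a finite set. In particular there is a finite set $P$ such that $Y$ is a smooth curve near each point of $Y\setminus P$.

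Suppose that the forward orbit of $x$ is infinite, and choose $n$ such that $(T^n(x),T^n(x))\notin P$. Near this point $Y$ coincides with the diagonal. For all large $k$ we have $\zeta_k\notin P$, and $(T\times T)^{n+k}$ maps the curve $Y$ near $\zeta_k$ into the diagonal. Near $\zeta_k$, the preimage of the diagonal is the graph of the deck transformation $g_k$ of the covering $T^k$ which takes $y_k$ to $z_k$. Hence $A\circ g_k=A$ on an interval. As $g_k$ is analytic, this holds on the whole circle.

If $k<l$, then $g_k$ and $g_l$ are both deck transformations of $T^l$. They are different, since $T^{l-1}\circ g_k=T^{l-1}$ while $T^{l-1}(g_l(y_l))=z_1\ne y_1=T^{l-1}(y_l)$. Different deck transformations differ at every point. So $A$ takes the value $A(0)$ at the infinitely many points $g_k(0)$, a contradiction.
\end{proof}

\noindent
\textbf{Proof of Theorem \ref{disc}:} Let $X$ be the thin set of pairs $(\y,\z)\in\mathcal Z\times\mathcal Z$ such that $A(y_k)\ne A(z_k)$ for some $k\ge1$. On $X\times(0,1)$ define
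$$f(\y,\z,\lambda)=\sum_{k\ge1}\lambda^{k-1}[A(y_k)-A(z_k)].$$
This function and its derivatives in $\lambda$ are locally H\"older, by the estimate in the proof of Lemma \ref{pair}. So, by Lemma \ref{zeros}, the values of $\lambda$ at which some $f(\y,\z,\cdot)$ vanishes form a thin set. It remains to show that, if $(\lambda,A)$ is not locked, then $X$ contains a pair of optimal paths from the same point.

If $R\equiv0$ we take $(\mathbf 0,\mathbf 0^*)$, which is in $X$ by Lemma \ref{rigid}. Otherwise all the paths contained in $\Lambda$ belong to $\mathcal Z$, and there is a tie $x\in\Lambda$. If the forward orbit of $x$ is infinite, take any two optimal paths from $x$ which split. By Lemma \ref{rigid} this pair is in $X$.

If the forward orbit of $x$ is finite, let $p$ be its first periodic point. Then $p$ is a tie: either $p=x$, or $p$ has a periodic and a non-periodic preimage in $\Lambda$. The periodic path from $p$ lies in $\Lambda$, so it is optimal, and there is another optimal path which splits from it. Again by Lemma \ref{rigid}, this pair is in $X$.

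The other assertions follow from Lemmas \ref{lock} and \ref{pieces}.
\qed

\bigskip

\noindent
\textbf{Proof of Theorem \ref{bkru}:} Call $A$ {\bf transversal} if different optimal paths from the same point always have different slopes. By Lemma \ref{pieces} it is enough to show that the potentials which are both locked and transversal form an open and dense subset of $C^r$. The locked ones are open by Lemma \ref{lock}. They are dense by Corollary \ref{probe}, since analytic functions are dense in $C^r$.

Transversality is an open condition. Indeed, let $A_n\to A$ in $C^1$, and suppose that each $A_n$ has two different optimal paths from the same point with equal slopes. Removing their common initial part multiplies the difference of the slopes by a positive number, so we can assume that they split. The functions $R_n$ converge uniformly to $R$. Passing to a limit, we obtain two optimal paths for $A$ which split and have equal slopes.

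For the density, consider periodic paths $\p,\q$ and a number $a\in\R$ such that $\q(a)$ is a path from $p_0$ different from $\p$. There are countably many such triples. For each of them, $\p(s)$ and $\q(a+s)$ are different paths from the same point for all $s$. Put
$$G_A(s)=S_A(\p(s))-S_A(\q(a+s)).$$
For $M\in\mathbb N$, the set of $A\in C^r$ such that $G_A$ and $G_A'$ have no common zero in $[-M,M]$ is open. We show that it is dense.

By Lemma \ref{pair}, the functional $\varphi\mapsto G_\varphi(s)$ is non-zero for each $s$. By compactness there is a finite-dimensional space $\mathcal P$ of trigonometric polynomials on which it is non-zero for all $|s|\le M+1$. For analytic $A$, the map $(s,\varphi)\mapsto G_{A+\varphi}(s)$ is then a smooth submersion on $(-M-1,M+1)\times\mathcal P$. By Sard's theorem, for almost every $\varphi\in\mathcal P$, zero is a regular value of $G_{A+\varphi}$ on this interval. This gives the density.

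By Baire's theorem, the locked potentials which belong to all these countably many open and dense sets are dense in $C^r$. They are transversal: by Lemma \ref{pieces}, two different optimal paths from the same point have the form $\p(s)$ and $\q(a+s)$ for one of our triples. Then $G_A(s)=0$, and so the difference of their slopes, which is $G_A'(s)$, is not zero.
\qed

\bigskip

We end with explicit families to which Theorem \ref{fam} applies, and with one which shows that its hypothesis cannot be dropped.

\begin{example}\label{ex}
Let $P$ be any real trigonometric polynomial, let $0<a<1$, and put
$$A(x)=P(x)+\varepsilon\log|1-a\,e^{2\pi ix}|.$$
For $n\ne0$ we have $\hat A(n)=\hat P(n)-\varepsilon\,a^{|n|}/(2|n|)$. So, for all but finitely many $\varepsilon$, none of these coefficients vanishes. By Theorem \ref{fam}, for every $t$ outside a closed set of dimension zero, the potential $A(x-t)$ has a unique maximizing probability, which is periodic, and its calibrated subaction is piecewise analytic.

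Now let $T(x)=2x$ and $A(x)=\cos2\pi(x-\omega)$. By \cite{Bou} we can choose $\omega$ so that the only maximizing probability is a non-periodic Sturmian measure. In the degenerate family $tA$, $t>0$, no pair $(1,tA)$ is locked. Nevertheless, by Theorem \ref{disc}, the pair $(\lambda,A)$ is locked for all $\lambda<1$ outside a set of dimension zero. So, even for this potential, the subaction $V$ of \cite{ILM} is the uniform limit of piecewise analytic functions $b_\lambda-\frac{m(A)}{1-\lambda}$, each governed by finitely many periodic orbits.
\end{example}

\end{document}
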